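\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\Co}{\mathcal{C}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{Absence of positive eigenvalues for hard-core many-body Hamiltonians and for junctions of open waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a many-body Schr\"odinger operator with hard cores and long-range interactions has no positive eigenvalue, for any number of particles and any shape of the cores, unless the configuration space of the system or of a subsystem has a bounded component. We also prove that junctions of open waveguides have no trapped mode, in every dimension and for all angles between the branches. The principal coefficient may be discontinuous. Both statements follow from one Rellich theorem with the optimal decay condition. Its main ingredient is a Carleman estimate whose weight is built on the gauge of a convex body that crosses all the interfaces at a right angle.
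\end{abstract}

\section{Introduction}

\textsc{Rellich} \cite{Re} showed that a square integrable solution of the Helmholtz equation outside a ball must vanish, and \textsc{Kato} \cite{Ka} extended this to decaying potentials. The potential of a many-body system does not decay along the collision planes. In that case positive eigenvalues were excluded by \textsc{Froese} and \textsc{Herbst} \cite{FH}. Their argument has two halves. A Mourre estimate shows that an eigenfunction decays faster than every exponential, and unique continuation from infinity shows that it is then zero.

When the particles have impenetrable cores, the first half still works: see \cite{BGS}, \cite{Gri}, and \cite{AIIS} for generalized eigenfunctions. The difficulty is in the second half. \textsc{Ito} and \textsc{Skibsted} \cite{IS} reduced it to high energy resolvent bounds for the subsystems. They completed this scheme for generalized two-body operators with strictly convex cores, such as the helium atom with a fixed extended nucleus. Such bounds are sensitive to trapped rays. As far as we know, the general problem has remained open, both for more particles and for other shapes.

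The same question arises for the Helmholtz equation in media with unbounded interfaces, where an eigenfunction is called a trapped mode. Trapped modes have been excluded for two media separated by a cone-like surface \cite{Ei}, for locally perturbed stratified media \cite{We}, for two aligned open waveguides \cite{BGH}, and for media that are homogeneous in a sector wider than $\pi$ \cite{BFHT}. For channels in a single homogeneous background, with constant principal part, \textsc{Epstein} and \textsc{Mazzeo} \cite{EM} obtain uniqueness from three-body scattering theory. For planar junctions of stratified media, whose background may change from one sector to the next, \textsc{Al Humaikani}, \textsc{Bonnet-Ben Dhia}, \textsc{Fliss} and \textsc{Hazard} \cite{ABFH} exclude trapped modes when the angles between the branches are at least $\pi/2$. Their method does not reach acute junctions or higher dimensions.

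We treat both questions with an idea from inverse problems. To prove a Carleman estimate with a discontinuous principal coefficient, \textsc{Baudouin} and \textsc{Mercado} \cite{BM} (see also \cite{BMO}) build the weight on the gauge function of a convex body. Convexity gives the sign of the interior terms, and the position of the body controls the interface terms. Their body is bounded by the interface. Ours will cross the interfaces orthogonally, so that the interface terms vanish. Homogeneous convex functions with this property were introduced in many-body scattering by \textsc{Yafaev} \cite{Ya}, who used them for radiation estimates.

\subsection{Setting and main results}

Let $X$ be a Euclidean space of dimension $N\ge1$. We write $x^Y$ for the orthogonal projection of $x$ on a subspace $Y$. Fix unit vectors $n_1,\dots,n_p$ that span $X$, and for $\ell>0$ set
$$T_\ell(x)=\big(\max(-\ell,\min(\ell,n_i\cdot x))\big)_{1\le i\le p}.$$

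\begin{Def}
A Borel function $f$ on $X$ is $\ell$-{\bf tame} if $f(x)=f(x')$ whenever $T_\ell(x)=T_\ell(x')$. It is tame if this holds for some $\ell$, and hence for all larger $\ell$. A set is tame if its indicator function is.
\end{Def}

The half-spaces $\{n_i\cdot x>c\}$ are tame. So is $f(x^Y)$, if $Y$ is spanned by some of the $n_i$ and $f$ has bounded support in $Y$. Any Borel function of finitely many tame functions is tame. We are free to enlarge the list of the $n_i$. Hence any medium made of finitely many homogeneous polyhedra, flat layers, and straight infinite or semi-infinite guides is tame. The guides may have arbitrary bounded cross-sections and arbitrary transverse profiles, and the medium may be changed at will in a ball.

We consider the operator
$$L=-a^{-1}\Div(a\nabla\,\cdot\,)+q_0+W\quad\text{in }L^2(\Om,a\,dx),$$
with Dirichlet conditions and real coefficients. We assume that $\Om\subset X$ is open, that $\Om$, $a$ and $q_0$ are $\ell$-tame, and that $a$ lies between two positive constants. We also assume that for every $\eps>0$
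\begin{equation}\label{form}
\int_\Om|q_0|w^2dx\le\eps\int_\Om|\nabla w|^2dx+C_\eps\int_\Om w^2dx,\qquad w\in H^1_0(\Om).
\end{equation}
Finally $W(x)=\sum_bW_b(x^b)$ is a finite sum, where $x^b$ is the projection on a nonzero subspace $X^b$ spanned by some of the $n_i$, and for some $\rho\in(0,1)$
\begin{equation}\label{long}
W_b\in C^1(X^b),\qquad \lim_{|y|\to\infty}W_b(y)=0,\qquad|\nabla W_b(y)|\le C(1+|y|)^{-1-\rho}.
\end{equation}
Then $L$ is the self-adjoint operator associated with the closed semibounded form
$$Q(w)=\int_\Om\big(|\nabla w|^2+(q_0+W)w^2\big)a\,dx,\qquad w\in H^1_0(\Om).$$
No regularity is required of $a$ or of $\partial\Om$.

We next describe the medium seen far away in a direction $\om\in X$. Let $X^\om$ be the span of the $n_i$ orthogonal to $\om$, let $X_\om$ be its orthogonal complement, and write $x=x^\om+x_\om$. If $f$ is $\ell$-tame, then $f(x+t\om)$ is independent of $t$ for large $t$, locally uniformly in $x$. Its final value is a tame function $f^\om$ of $x^\om$ alone, and
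\begin{equation}\label{far}
f(x)=f^\om(x^\om)\quad\text{if }\ \sgn(n_i\cdot\om)\,n_i\cdot x>\ell\ \text{ for all $i$ with }n_i\cdot\om\ne0 .
\end{equation}
This defines $\Om^\om\subset X^\om$, $a^\om$ and $q_0^\om$. We set $W^\om=\sum_{\om^b=0}W_b$. These data satisfy the above assumptions in $X^\om$; for (\ref{form}), use test functions $v(x^\om)\zeta(x_\om-t\om)$ with $\zeta$ fixed and $t$ large. We call the corresponding operator $L^\om$ a {\bf section} of $L$. When $X^\om=\{0\}$, it is multiplication by the number $q_0^\om$ on a space of dimension one, or zero if $\Om^\om=\emptyset$. A section of a section is a section, because for $\om'\in X^\om$ and small $\eps>0$
\begin{equation}\label{iter}
(L^\om)^{\om'}=L^{\om+\eps\om'} .
\end{equation}

Our only spectral hypothesis is a very weak form of unique continuation:
\begin{equation}\tag{U}
\begin{array}{c}
\text{for $\om\neq0$, no eigenfunction of $L^\om$ with a positive eigenvalue}\\
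\text{has bounded support.}
\end{array}
\end{equation}
For $X^\om=\{0\}$ it says that $q_0^\om\le0$ or $\Om^\om=\emptyset$.

\begin{Thm}\label{main}
Assume {\rm(U)} and let $E>0$. Let $u$ solve $Lu=Eu$ weakly in $\Om\cap\{|x|>R_1\}$, with $hu\in H^1_0(\Om)$ for all $h\in C_c^\infty(\{|x|>R_1\})$. If
\begin{equation}\label{decay}
\lim_{R\to\infty}\frac1R\int_{\Om\cap\{R<|x|<2R\}}|u|^2dx=0,
\end{equation}
then $u$ vanishes outside a ball.
\end{Thm}

The function $\sin|x|/|x|$ in $\RR^3$ shows that boundedness of the quotient in (\ref{decay}) is not enough. Hypothesis (U) cannot be dropped either, since the Dirichlet Laplacian on two crossing strips has a ground state \cite{SRW}.

\medskip
\noindent\textbf{Hard cores.} Let $(X^b)$ be a finite family of nonzero subspaces with sum $X$, and let $O_b\subset X^b$ be arbitrary compact sets, possibly empty. Let $V_b=W_b+S_b$, where $W_b$ satisfies (\ref{long}) and $S_b$ has bounded support and satisfies (\ref{form}) on $X^b\setminus O_b$. We assume that $S_b$ is locally bounded on $X^b\setminus O_b$, except at finitely many points if $\dim X^b\ge2$. This allows Coulomb potentials in $\RR^3$. For every nonzero sum $Y$ of some of the $X^b$, set
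$$\Om_Y=\{x\in Y:\ x^b\notin O_b\text{ whenever }X^b\subset Y\},\qquad H_Y=-\Delta+\sum_{X^b\subset Y}V_b(x^b),$$
with Dirichlet conditions on $\partial\Om_Y$. The full Hamiltonian is $H_X$, and the other $H_Y$ describe its subsystems.

\begin{Thm}\label{hard}
If no $\Om_Y$ has a bounded connected component, then no $H_Y$ has a positive eigenvalue.
\end{Thm}

The converse is clear, since a bounded component produces eigenvalues tending to $+\infty$. The hypothesis holds if every $O_b$ is star-shaped about the origin, for then $t\Om_Y\subset\Om_Y$ when $t\ge1$. This covers any number of hard spheres with interactions as above. It also holds for an atom with any number of point electrons and a fixed nucleus of any shape with connected complement.

\medskip
\noindent\textbf{Open waveguides.} For junctions we obtain the following result, in which no angle appears.

\begin{Thm}\label{guide}
Let $N\ge2$, and let $a$ and $k$ be tame functions on $\RR^N$ that lie between two positive constants. Let $u\in H^1_{\rm loc}$ satisfy $(\ref{decay})$ and
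$$\Div(a\nabla u)+k^2u=0\quad\text{in }\{|x|>R_1\}.$$
\begin{enumerate}
\item If $a$ takes finitely many values, each on a semialgebraic set (for instance if $a=1$), then $u=0$.
\item If $N=2$, then $u$ vanishes outside a ball, with no further assumption on $a$.
\end{enumerate}
\end{Thm}

The proof of Theorem \ref{main} is an induction on $N$ that uses two convex functions. The first is the function of \textsc{Graf} \cite{Gra}, in the form given by \textsc{Derezi\'nski} \cite{De}. It has enough convexity for the method of \cite{FH} to give exponential decay, as is known for hard cores \cite{Gri,IS}. As a Carleman weight, however, it leaves errors of size $|x|^{-1}$. These are not integrable along rays, so the radial convexity of a weight of linear growth cannot absorb them. The second function is the gauge. Its Hessian is degenerate on open cones, but its errors are $O(|x|^{-1-\rho})$. This gives unique continuation from infinity without any resolvent bound.

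In Section 2 we prove the Carleman estimate and construct its weight. Section 3 contains the decay estimates and the proofs of the three theorems. Graf's function is constructed in the Appendix.

\section{A Carleman estimate at infinity}

Hypothesis (U) is not used in this section. Since the coefficients are real, we work with real functions. An integral written without a differential is taken over $\Om$ against $a\,dx$, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to this measure.

We say that $\psi\in C^\infty(X)$ is {\bf adapted} if
\begin{equation}\tag{Tg}
n_i\cdot\nabla\psi=0\quad\text{on the slab }\{|n_i\cdot x|<\ell\},\qquad i=1,\dots,p.
\end{equation}
Derivatives and smooth functions of adapted functions are adapted. We set
$$A_\psi=2\nabla\psi\cdot\nabla+\Delta\psi,\qquad \Er_\psi=\Delta^2\psi+2\nabla\psi\cdot\nabla W,$$
$$\Co_\psi(w)=4\int D^2\psi(\nabla w,\nabla w)-\int\Er_\psi w^2 .$$

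\begin{Def}
A weight function is an adapted function $\varphi$, with bounded derivatives of every positive order, such that for some $c,C,R_0>0$ and all $|x|\ge R_0$
\begin{gather}
D^2\varphi\ge0,\qquad D^2\varphi(\nabla\varphi,\nabla\varphi)\ge c|x|^{-1-\rho},\tag{$H_1$}\\
|\Er_\varphi|\le C|x|^{-1-\rho}.\tag{$H_2$}
\end{gather}
\end{Def}

\begin{Thm}\label{carl}
Let $\varphi$ be a weight function. There are $C,s_0>0$ such that
\begin{equation}\label{C}
s^3\int|x|^{-1-\rho}e^{2s\varphi}v^2\le C\int e^{2s\varphi}\big((L-E)v\big)^2
\end{equation}
for all $s\ge s_0$, all $E\in\RR$ and all $v\in D(L)$ with bounded support in $\{|x|\ge R_0\}$.
\end{Thm}

\subsection{Commutator computations}

Since the interfaces have no regularity, we cannot integrate by parts on each side of them. We use the flow of $\nabla\psi$ instead.

\begin{Lem}\label{calc}
Let $\psi$ be adapted, let $h$ be smooth and let $w\in H^1_0(\Om)$ have bounded support. Then
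\begin{gather}
(hw,A_\psi w)=-\int(\nabla\psi\cdot\nabla h)\,w^2,\label{ibp}\\
L(\psi w)=\psi Lw-A_\psi w\quad\text{in the weak sense}.\label{leib}
\end{gather}
If the derivatives of $\psi$ of positive order are bounded, then for all $w\in D(L)$ and $E\in\RR$
\begin{equation}\label{vir}
2\big((L-E)w,A_\psi w\big)=\Co_\psi(w).
\end{equation}
\end{Lem}

\begin{proof}
Let $\Phi_t$ be the local flow of $2\nabla\psi$ and $J_t$ its Jacobian. By (Tg), $n_i\cdot x$ is constant on every trajectory that meets the $i$-th slab, and the other trajectories stay on one side of the slab. Hence $\Phi_t$ preserves $T_\ell$, and therefore $\Om$, $a$ and $q_0$. For $g\in W^{1,1}(\Om)$ with bounded support, $\int J_t\,g\circ\Phi_t$ is thus independent of $t$. Differentiating, we get
\begin{equation}\label{div}
\int\Div(g\nabla\psi)=0 .
\end{equation}
The choice $g=hw^2$ gives (\ref{ibp}). The choice $g=w\zeta$, with $\zeta$ a test function, gives (\ref{leib}).

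Assume now that the derivatives are bounded. The operators $U_tw=J_t^{1/2}\,w\circ\Phi_t$ are unitary and preserve $H^1_0(\Om)$. For $w\in H^1_0(\Om)$ we have $t^{-1}(U_tw-w)\to A_\psi w$ in $L^2$, and in particular $(w,A_\psi w)=0$. A change of variables gives
$$Q(U_tw)=\int|M_t\nabla w+b_tw|^2+\int(q_0+W\circ\Phi_{-t})w^2,$$
with $M_t=I+2tD^2\psi+O(t^2)$ and $b_t=t\nabla\Delta\psi+O(t^2)$ uniformly on $X$. The derivative of this expression at $t=0$ is
$$4\int D^2\psi(\nabla w,\nabla w)+\int\nabla\Delta\psi\cdot\nabla(w^2)-2\int(\nabla\psi\cdot\nabla W)w^2 .$$
This equals $\Co_\psi(w)$, by (\ref{div}) for the adapted function $\Delta\psi$ and a truncation of $w^2$. On the other hand $Q$ is semibounded, so for $w\in D(L)$
$$Q(U_tw)-Q(w)=2(Lw,U_tw-w)+Q(U_tw-w)\ge2(Lw,U_tw-w)-Ct^2 .$$
Divide by $t$. The limits $t\to0^+$ and $t\to0^-$ give the two inequalities that make up (\ref{vir}).
\end{proof}

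Identity (\ref{leib}) is local. Applied to $e^{-\phi}$, with $\phi$ adapted, it gives
\begin{equation}\label{conj}
e^{\phi}L(e^{-\phi}w)=Lw-|\nabla\phi|^2w+A_\phi w .
\end{equation}

\subsection{Proof of the estimate}

Let $w=e^{s\varphi}v$. By (\ref{leib}) and (\ref{conj}), $w\in D(L)$ and $e^{s\varphi}(L-E)v=P_1w+P_2w$, where
$$P_1w=(L-E)w-s^2|\nabla\varphi|^2w,\qquad P_2w=sA_\varphi w .$$
By (\ref{vir}), and by (\ref{ibp}) with $h=|\nabla\varphi|^2$,
$$2(P_1w,P_2w)=4s\int D^2\varphi(\nabla w,\nabla w)+\int\big(4s^3D^2\varphi(\nabla\varphi,\nabla\varphi)-s\Er_\varphi\big)w^2 .$$
There is no boundary term and no interface term. Hypotheses $(H_1)$ and $(H_2)$ now give
$$\|P_1w+P_2w\|^2\ge2(P_1w,P_2w)\ge(4cs^3-Cs)\int|x|^{-1-\rho}w^2,$$
which is (\ref{C}) for large $s$.\qed

\subsection{Construction of the weight}

The gauge of a compact convex neighborhood $K$ of the origin is $\mu(x)=\inf\{t>0:x\in tK\}$. It is convex and positively homogeneous of degree one. The next lemma is a short construction of a gauge with the property used in \cite{Ya}.

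\begin{Lem}\label{gauge}
There are $\kappa>0$ and a gauge $\mu\ge|x|$, smooth on $X\setminus\{0\}$, such that for every $i$
\begin{equation}\label{perp}
n_i\cdot\nabla\mu(x)=0\quad\text{whenever}\quad|n_i\cdot x|<\kappa|x| .
\end{equation}
\end{Lem}

\begin{proof}
For each unit vector $\om$ choose $c_\om\in(0,1)$ so that the closed cap $\{|y|=1,\ \om\cdot y\ge c_\om\}$ meets no hyperplane $n_i^\perp$ with $n_i\cdot\om\ne0$. Finitely many of the open caps, with centers $\om_j$, cover the unit sphere. Choose $\kappa>0$ so that $|n_i\cdot y|\ge\kappa$ on the $j$-th cap whenever $n_i\cdot\om_j\neq0$.

Set $l_j(x)=\om_j\cdot x/c_{\om_j}$. By compactness, $\max_jl_j(x)\ge\lambda|x|$ for some $\lambda>1$. Take a smooth convex function $\eta$ with $\eta=0$ on $(-\infty,1]$ and $\eta(\lambda)=1$, and define
$$G(x)=\sum_j\eta(l_j(x)),\qquad K=\{G\le1\}.$$
The set $K$ is a closed convex neighborhood of $0$. On $K$ every $l_j$ is at most $\lambda$, so $K$ lies in the unit ball and its gauge satisfies $\mu\ge|x|$. On $\partial K$ convexity gives $x\cdot\nabla G\ge G(x)-G(0)=1$. Hence $\mu$ is smooth off the origin, and on $\partial K$ the vector $\nabla\mu$ is a multiple of $\nabla G$.

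Thus, for $x\in\partial K$, $\nabla\mu(x)$ is a combination of those $\om_j$ for which $l_j(x)>1$. For such $j$ we have $l_j(x)>|x|$, so $x/|x|$ lies in the $j$-th cap. If $|n_i\cdot x|<\kappa|x|$, all these $\om_j$ are therefore orthogonal to $n_i$. This proves (\ref{perp}) on $\partial K$, and homogeneity does the rest.
\end{proof}

If $|x^b|<\kappa|x|$, then $\nabla\mu(x)$ is orthogonal to $X^b$ by (\ref{perp}). Otherwise $|\nabla W_b(x^b)|\le C|x|^{-1-\rho}$. Together with homogeneity and $x\cdot\nabla\mu=\mu$, this gives
\begin{equation}\label{mu}
|\nabla\mu|\ge1,\qquad|D^j\mu|\le C_j|x|^{1-j},\qquad|\nabla\mu\cdot\nabla W|\le C|x|^{-1-\rho}.
\end{equation}
Moreover $\mu$ satisfies (Tg) in $\{|x|\ge\ell/\kappa\}$.

\begin{Prop}\label{weight}
There is a weight function equal to $\mu-\mu^{1-\rho}$ outside a ball.
\end{Prop}

\begin{proof}
Take $\varphi=F(\mu)$, where $F$ is smooth, $F(t)=t-t^{1-\rho}$ for large $t$, and $F(\mu)$ is constant on $\{|x|\le\ell/\kappa\}$. Then $\varphi$ is adapted and has bounded derivatives. For large $t$ we have $\rho\le F'\le1$ and $F''=\rho(1-\rho)t^{-1-\rho}$. Since $\mu$ is convex,
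$$D^2\varphi=F'(\mu)D^2\mu+F''(\mu)\nabla\mu\otimes\nabla\mu\ge F''(\mu)\nabla\mu\otimes\nabla\mu$$
for large $|x|$. With (\ref{mu}) this gives $(H_1)$. Hypothesis $(H_2)$ follows from (\ref{mu}) and $\Delta^2\varphi=O(|x|^{-3})$.
\end{proof}

\section{Absence of positive eigenvalues}

The second convex function is provided by the following lemma, which goes back to \cite{Gra,De}. The Appendix contains a proof in our setting.

\begin{Lem}\label{graf}
For every $\eps>0$ there is a convex adapted function $r>|x|$ with the following properties. The function $\beta=r^2-|x|^2$ is tame and bounded together with all its derivatives. The function $\psi=r^2/2$ satisfies $|\Er_\psi|\le\eps$. If $Z=\nabla\psi\cdot\nabla$ and $\gamma=|\nabla\psi|^2-r^2$, then $\gamma$ and $Z\gamma$ are bounded.
\end{Lem}

We prove Theorem \ref{main} by induction, and assume it in the dimensions $1,\dots,N-1$. Let $\om\neq0$. Then $\dim X^\om<N$, and $L^\om$ satisfies (U) by (\ref{iter}). An eigenfunction of $L^\om$ with a positive eigenvalue would have bounded support, by the induction hypothesis or trivially if $X^\om=\{0\}$. So (U) gives:
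\begin{equation}\label{noth}
\text{for $\om\ne0$, the operator $L^\om$ has no positive eigenvalue.}
\end{equation}

Let $E$ and $u$ be as in Theorem \ref{main}. Fix $C_\mu\ge1$ with $\mu\le C_\mu|x|$, set
$$c_1=16C_\mu+1,\qquad c_2=c_1+1,\qquad\eps=E/c_2,$$
and take $r$ and $\psi$ from Lemma \ref{graf}. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

We replace $u$ by $(1-\chi(r/t_0))u$ with $t_0$ large. By (\ref{leib}) we then have
$$(L-E)u=f\ \text{ in }\Om,\qquad f\in L^2\text{ with bounded support}.$$
Testing with $h^2u$ and using (\ref{form}) gives, for Lipschitz $h$ with bounded support,
\begin{equation}\label{cacc}
\|h\nabla u\|\le C\big(\|hu\|+\|u\nabla h\|+\|hf\|\big).
\end{equation}

\subsection{A positive commutator}

The next statement is the form of the Mourre estimate that we need.

\begin{Prop}\label{mourre}
Let $e>0$. Let $w_j\in D(L)$ satisfy $\|w_j\|=1$ and $\|(L-e)w_j\|\to0$, and suppose that $w_j\to0$ in $L^2$ on bounded sets. Then
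$$\liminf_{j\to\infty}\int D^2\psi(\nabla w_j,\nabla w_j)\ge e .$$
\end{Prop}

\begin{proof}
The sequence is bounded in $H^1_0(\Om)$. We pass to a subsequence along which the integral tends to its lower limit.

\emph{Splitting.} Let $\nu_{i,j}$ be the image of $w_j^2a\,dx$ under $x\mapsto n_i\cdot x$. After a further extraction, $\nu_{i,j}$ converges vaguely to a finite measure $\nu_i$ on $\RR$. For fixed $M$ and $R$ we have $\limsup_j\nu_{i,j}(M\le|t|\le2R)\le\nu_i(|t|\ge M)$. So if $R_j\to\infty$ slowly enough,
\begin{equation}\label{gap}
\lim_{M\to\infty}\limsup_{j\to\infty}\nu_{i,j}(M\le|t|\le2R_j)=0,\qquad i=1,\dots,p.
\end{equation}
Take smooth functions with $\chi_{-1}^2+\chi_0^2+\chi_1^2=1$, where $\chi_0$ is supported in $[-2,2]$ and $\chi_{\pm1}$ in $\pm[1,\infty)$. For $\sigma\in\{-1,0,1\}^p$ set
$$\theta_j^\sigma(x)=\prod_i\chi_{\sigma_i}(n_i\cdot x/R_j),\qquad v_j^\sigma=\theta_j^\sigma w_j .$$
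We have $\sum_\sigma(\theta_j^\sigma)^2=1$ and $\nabla\theta_j^\sigma=O(1/R_j)$, and $D^2\psi$ is bounded. It is therefore enough to fix $\sigma$, drop it from the notation, and prove
\begin{equation}\label{piece}
\liminf_{j\to\infty}\Big(\int D^2\psi(\nabla v_j,\nabla v_j)-e\|v_j\|^2\Big)\ge0 .
\end{equation}
Since $\psi$ is convex, we may assume that $\|v_j\|\not\to0$.

\emph{The limit operator.} Let $Y$ be the span of the $n_i$ with $\sigma_i=0$, and let $K_M$ be multiplication by the indicator of $\{|x^Y|\le M\}$. By (\ref{gap}),
\begin{equation}\label{tight}
\lim_{M\to\infty}\limsup_{j\to\infty}\|(1-K_M)v_j\|=0 .
\end{equation}
As $v_j\to0$ on bounded sets, this forces $Y\ne X$. It also gives $M$, an index $j$ with $R_j>M$, and a point $x$ in the support of $\theta_j$ with $|x^Y|\le M$. The vector $\om=x-x^Y$ satisfies $\sgn(n_i\cdot\om)=\sigma_i$ for all $i$. Hence $X^\om=Y$ and $\om\ne0$.

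For large $j$, (\ref{far}) applies to $\Om$, $a$, $q_0$ and $\beta$ near the support of $\theta_j$. There $\psi$ is the sum of $|x_\om|^2/2$ and a function of $x^\om$. Its Hessian is block diagonal and nonnegative, so
\begin{equation}\label{block}
D^2\psi(\nabla v_j,\nabla v_j)\ge|\nabla_{x_\om}v_j|^2 .
\end{equation}
Let $\tilde L=L^\om-\Delta_{x_\om}$ on $\Om^\om\times X_\om$, and let $\tilde Q$ be its form. For $\zeta\in H^1_0(\Om^\om\times X_\om)$,
\begin{align*}
\tilde Q(v_j,\zeta)-e(v_j,\zeta)={}&\big((L-e)w_j,\theta_j\zeta\big)+\int\nabla\theta_j\cdot(w_j\nabla\zeta-\zeta\nabla w_j)\\
&+\int(W^\om-W)v_j\zeta .
\end{align*}
If $\om^b\ne0$, then $|x^b|\ge R_j$ on the support of $\theta_j$. So the right-hand side is $o(1)\|\zeta\|_{H^1}$. By the spectral theorem,
\begin{equation}\label{loc}
\|\mathbf 1_{\{|\tilde L-e|>\eta\}}v_j\|\to0\qquad\text{for every }\eta>0 .
\end{equation}

\emph{Low frequencies along $X_\om$.} Let $\Pi(\lambda,\eta)$ be the spectral projection of $L^\om$ on $[\lambda-\eta,\lambda+\eta]$. The operator $K_M\Pi(\lambda,1)$ is compact, by the compact Sobolev embedding on bounded sets. For $\lambda>0$, (\ref{noth}) shows that $\Pi(\lambda,\eta)\to0$ strongly as $\eta\to0$. Hence $\|K_M\Pi(\lambda,\eta)\|\to0$. Given $\delta\in(0,e)$, a finite covering shows that this convergence is uniform for $\lambda\in[\delta,e]$.

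Let $\hat v_j(\xi)$ be the unitary Fourier transform of $v_j$ in $x_\om$. By (\ref{loc}), $\hat v_j(\xi)-\Pi(e-|\xi|^2,\eta)\hat v_j(\xi)\to0$ in $L^2$. Letting $j\to\infty$ and then $\eta\to0$, we find that $K_M\hat v_j\to0$ in $L^2(\{|\xi|^2\le e-\delta\})$ for every $M$. By (\ref{tight}) the same holds for $\hat v_j$. Thus
$$\|\nabla_{x_\om}v_j\|^2\ge(e-\delta)\|v_j\|^2-o(1).$$
Since $\delta$ is arbitrary, (\ref{block}) gives (\ref{piece}).
\end{proof}

\subsection{Square integrability}

We glue the two convex functions, using $\psi$ at distances up to a large number $t$ and the gauge farther out. Let $\vartheta$ be smooth and convex on $[0,\infty)$, with $\vartheta(z)=z^2/2$ for $z\le2$ and $\vartheta'(z)\le\min(z,3)$. Let $\mathcal M(y,z)$ be a regularized maximum: it is smooth and convex, its first derivatives lie in $[0,1]$, and it equals $\max(y,z)$ when $|y-z|\ge1$. Set
$$\psi_t=t^2\mathcal M\big(\vartheta(r/t),\ 8\mu/t-c_1\big).$$

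\begin{Lem}\label{glue}
For large $t$, the function $\psi_t$ is convex and adapted, has bounded derivatives of every positive order, and equals $\psi$ on $\{r\le2t\}$. With $C$ independent of $t$, we have $|\nabla\psi_t|\le Cr$, $|D^2\psi_t|\le C$ and
\begin{equation}\label{err}
|\Er_{\psi_t}|\le\eps+Ct^{-\rho}\ \text{ on }\{r\le c_2t\},\qquad|\Er_{\psi_t}|\le Ct\,r^{-1-\rho}\ \text{ on }\{r\ge c_2t\}.
\end{equation}
\end{Lem}

\begin{proof}
Convexity follows from that of $r$ and $\mu$. On $\{r\le2t\}$ we have $8\mu/t-c_1\le-1$, so $\psi_t=\psi$. Elsewhere, for large $t$, $\mu$ satisfies (Tg) and $\mu\ge r/2$. Hence $\psi_t$ is adapted.

On $\{r\ge c_2t\}$ we have $8\mu/t-c_1\ge3r/t+1\ge\vartheta(r/t)+1$. There $\psi_t=8t\mu-c_1t^2$, and the bounds follow from (\ref{mu}).

On $\{2t\le r\le c_2t\}$ we can write $\psi_t=t^2H(\psi/t^2,\mu/t)$. Here $H$ is a fixed smooth function with $0\le\partial_1H\le1$, evaluated on a fixed compact set. We have $\nabla\psi=O(t)$, the higher derivatives of $\psi$ are bounded, and $D^j\mu=O(t^{1-j})$. The chain rule and (\ref{mu}) give the bounds on $\nabla\psi_t$ and $D^2\psi_t$, and also
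$$\Delta^2\psi_t=\partial_1H\,\Delta^2\psi+O(t^{-1}),\qquad\nabla\psi_t\cdot\nabla W=\partial_1H\,\nabla\psi\cdot\nabla W+O(t^{-\rho}).$$
Thus $\Er_{\psi_t}=\partial_1H\,\Er_\psi+O(t^{-\rho})$.
\end{proof}

\begin{Prop}\label{L2}
The function $u$ belongs to $D(L)$.
\end{Prop}

\begin{proof}
By (\ref{cacc}) it suffices to show that $u\in L^2$. Let $m(t)=\int_{r<t}u^2$ and suppose that $m(t)\to\infty$. By (\ref{decay}), $m(t)/t\to0$. So there is a sequence of values $t\to\infty$ such that
\begin{equation}\label{good}
m(t')\le2\,(t'/t)\,m(t)\qquad\text{for all }t'\ge t .
\end{equation}
We keep $t$ in this sequence. By (\ref{err}), (\ref{good}) and a sum over dyadic shells,
$$\int|\Er_{\psi_t}|u^2\le(2c_2\eps+Ct^{-\rho})\,m(t)=(2E+o(1))\,m(t).$$

Let $u_\tau=\chi(r/\tau)u$. For large $\tau$, (\ref{leib}) gives $u_\tau\in D(L)$ and
\begin{equation}\label{cut}
|(L-E)u_\tau-f|\le C\tau^{-1}(|u|+|\nabla u|)\,\mathbf 1_{\{\tau\le r\le2\tau\}} .
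\end{equation}
Fix $t$, apply (\ref{vir}) to $\psi_t$ and $u_\tau$, and let $\tau\to\infty$. By (\ref{cacc}), the error (\ref{cut}) contributes at most $C_t\,m(3\tau)/\tau$, which tends to zero. Hence $\Co_{\psi_t}(u_\tau)\to2(f,A_\psi u)$, and this number does not depend on $t$. Since $\psi_t$ is convex, we obtain
\begin{equation}\label{small}
4\int_{r<2t}D^2\psi(\nabla u,\nabla u)\le C+(2E+o(1))\,m(t).
\end{equation}

Now let $w_t=u_t/\|u_t\|$. As $\|u_t\|^2\ge m(t)\to\infty$, these functions tend to zero on bounded sets. By (\ref{cut}), (\ref{cacc}) and (\ref{good}), $\|(L-E)w_t\|\to0$. By (\ref{small}) and (\ref{good}),
$$\limsup_{t\to\infty}\int D^2\psi(\nabla w_t,\nabla w_t)\le E/2 .$$
This contradicts Proposition \ref{mourre}.
\end{proof}

\subsection{Exponential decay}

Here we follow the method of \cite{FH}.

\begin{Prop}\label{expo}
For every $\alpha>0$, the functions $e^{\alpha r}u$ and $e^{\alpha r}\nabla u$ belong to $L^2$.
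\end{Prop}

\begin{proof}
By (\ref{cacc}), $e^{\alpha r}u\in L^2$ implies $e^{\alpha r}\nabla u\in L^2$. Suppose that
$$\alpha_0=\sup\{\alpha\ge0:\ e^{\alpha r}u\in L^2\}<\infty .$$
Let $\delta\in(0,1)$ and $\alpha=\max(0,\alpha_0-\delta/2)$. Define $F_j$ by $F_j(0)=0$ and $F_j'(z)=\alpha+\delta\chi(z/j)$, and set
$$\phi=F_j(r),\qquad g=F_j'(r)/r\ge0,\qquad w_j=e^{\phi}u/\|e^{\phi}u\| .$$
For each $j$ the function $\phi-\alpha r$ is bounded, so $w_j\in D(L)$. As $j\to\infty$, $\phi$ increases to $(\alpha+\delta)r$, and $\alpha+\delta>\alpha_0$. Hence $\|e^\phi u\|\to\infty$, and $w_j\to0$ in $H^1$ on bounded sets.

Since $\nabla\phi=g\nabla\psi$, we have $A_\phi=gA_\psi+Zg$. By (\ref{conj}),
\begin{equation}\label{eqw}
(L-E)w_j=(|\nabla\phi|^2-Zg)w_j-gA_\psi w_j+f_j,
\end{equation}
where $f_j\to0$ in $L^2$ with support in a fixed ball. From $|\nabla r|^2=1+\gamma/r^2$, $Zr=r+\gamma/r$ and $|zF_j''|+|z^2F_j'''|\le C\delta$ we get
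\begin{equation}\label{coef}
g+|Zg|+|Z^2g|\le\frac Cr,\qquad\big||\nabla\phi|^2-\alpha_0^2\big|+\big|Z|\nabla\phi|^2\big|\le C\delta+\frac C{r^2},
\end{equation}
with $C$ independent of $j$ and $\delta$.

If $\alpha=0$, the right-hand side of (\ref{eqw}) has bounded support. If $\alpha>0$, then $\alpha<\alpha_0$, so $w_j$ and $\nabla w_j$ decay exponentially in $L^2$. In both cases $r(L-E)w_j\in L^2$. We may thus apply (\ref{vir}) to $\psi_t$ and $w_j$, and let $t\to\infty$ by Lemma \ref{glue} and dominated convergence. So (\ref{vir}) holds for $\psi$ and $w_j$. The same decay justifies (\ref{ibp}) with $h=|\nabla\phi|^2-Zg$. Inserting (\ref{eqw}), we find
$$\Co_\psi(w_j)+2\|g^{1/2}A_\psi w_j\|^2=2\int\big(Z^2g-Z|\nabla\phi|^2\big)w_j^2+2(f_j,A_\psi w_j).$$
By (\ref{coef}), as $j\to\infty$,
\begin{equation}\label{fh}
4\int D^2\psi(\nabla w_j,\nabla w_j)+2\|g^{1/2}A_\psi w_j\|^2\le\eps+C\delta+o(1).
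\end{equation}
In particular $g^{1/2}A_\psi w_j$ is bounded in $L^2$. It tends to zero on bounded sets and $g\le C/r$, so $\|gA_\psi w_j\|\to0$. Then (\ref{eqw}) and (\ref{coef}) give
$$\limsup_{j\to\infty}\|(L-E-\alpha_0^2)w_j\|\le C\delta .$$

Let $\delta\to0$ along a sequence, and choose $j$ large enough for each $\delta$. The resulting functions satisfy the hypotheses of Proposition \ref{mourre} with $e=E+\alpha_0^2$. With (\ref{fh}) this yields $4e\le\eps$, which is false because $\eps<E$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi$ be the weight of Proposition \ref{weight}. Take $t_1$ so large that on $\{\mu\ge t_1\}$ we have $f=0$ and $|x|\ge\max(R_0,\ell/\kappa)$, and $\varphi$ is an increasing function of $\mu$. Apply Theorem \ref{carl} to
$$v=\big(1-\chi(\mu/t_1)\big)\chi(\mu/\tau)\,u .$$
Both cut-off functions are adapted. By (\ref{leib}), $(L-E)v$ is bounded by $C(|u|+|\nabla u|)$ and is supported in the two shells $\{t_1\le\mu\le2t_1\}$ and $\{\tau\le\mu\le2\tau\}$. For fixed $s$, the contribution of the second shell tends to zero as $\tau\to\infty$, by Proposition \ref{expo}. Dividing (\ref{C}) by the value of $e^{2s\varphi}$ on $\{\mu=2t_1\}$, we get
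$$s^3\int_{\mu>2t_1}|x|^{-1-\rho}u^2\le C\qquad\text{for all }s\ge s_0 .$$
Hence $u=0$ on $\{\mu>2t_1\}$, and the induction is complete.
\end{proof}

To check (U) we use the classical unique continuation theorem \cite[Section 17.2]{Ho}. It states that if $v\in H^1_{\rm loc}$ solves $\Delta v=Vv$ in a connected open set, with $V$ locally bounded, and $v$ vanishes on a nonempty open subset, then $v=0$.

\begin{proof}[Proof of Theorem \ref{hard}]
Each subsystem satisfies the same hypotheses, so it suffices to treat $H_X$. Take for the $n_i$ the union of orthonormal bases of the $X^b$. Then $H_X=L$ with $\Om=\Om_X$, $a=1$ and $q_0=\sum_bS_b(x^b)$, and (\ref{form}) follows from Fubini's theorem.

Let $\om\in X$, possibly zero, and let $Y$ be the sum of the $X^b$ orthogonal to $\om$. Then $X^b\subset Y$ if and only if $\om^b=0$. Hence $\Om^\om=\Om_Y\times(X^\om\cap Y^\perp)$, with the convention $\Om_{\{0\}}=\{0\}$. If $X^\om=\{0\}$, then $L^\om=0$. Otherwise every component of $\Om^\om$ is unbounded. The potential is locally bounded off finitely many affine subspaces of codimension at least two, and these do not disconnect any component. By unique continuation, $L^\om$ has no eigenfunction with bounded support.

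For $\om\ne0$ this is (U). By Theorem \ref{main}, an eigenfunction of $H_X$ with a positive eigenvalue has bounded support. The case $\om=0$ then shows that there is none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{guide}]
Take $\Om=\RR^N$, $W=0$, $E=\inf k^2/a>0$ and $q_0=E-k^2/a$. The equation becomes $Lu=Eu$. Since $q_0\le0$, the sections of dimension zero satisfy the condition in (U). If $N=2$, the other sections with $\om\ne0$ are Sturm--Liouville operators on the line. For them the condition follows from uniqueness for the first order system satisfied by $(v,a^\om v')$. Theorem \ref{main} gives the second statement.

Under the hypothesis of the first statement, each $a^\om$ also takes finitely many values on semialgebraic sets, by the Tarski--Seidenberg theorem. We claim that unique continuation holds in any connected open set $G$ for $\Div(a\nabla v)=Vv$, with such a coefficient $a$ and bounded $V$. By semialgebraic stratification \cite{BCR}, we can remove from $G$ a closed semialgebraic set of codimension at least two so that, near each remaining point, $a$ is constant on each side of a smooth hypersurface. The remaining set is connected. Suppose that $v$ vanishes on an open part of such a neighborhood. Then it vanishes on one whole side. Consequently $a\nabla v=a_*\nabla v$ in the neighborhood, where $a_*$ is the value of $a$ on the other side. So $a_*\Delta v=Vv$ there, and $v$ vanishes in the whole neighborhood. The claim follows by connectedness.

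Applied in $X^\om$, the claim gives (U), so $u$ vanishes outside a ball by Theorem \ref{main}. Applied in $\{|x|>R_1\}$, it gives $u=0$.
\end{proof}

\section*{Appendix: Proof of Lemma \ref{graf}}

\emph{Smooth tame functions.} Such functions form an algebra $\mathcal T$. If $T_{2l}(x)=T_{2l}(x')$, then $T_l(tx+y)=T_l(tx'+y)$ for $t$ near $1$ and $y$ near $0$. So $\mathcal T$ is stable under partial derivatives and under $x\cdot\nabla$.

The hyperplanes $n_i\cdot x=\pm l$ cut $X$ into finitely many closed polyhedra. Each is the sum of a compact polytope and of its recession cone, and $T_l$ is constant along the directions of that cone. Hence every fiber of $T_l$ meets a fixed ball, and every element of $\mathcal T$ is bounded.

\emph{The basic function.} Let $Y$ run over the subspaces spanned by subsets of the $n_i$, including $\{0\}$. There is $C_0$ such that
$$|x^{Y+\RR n_i}|^2\le C_0\big(|x^Y|^2+|n_i\cdot x|^2\big)\qquad\text{for all }x,\ Y\text{ and }i.$$
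Fix $M>5C_0+1$ and set
$$\beta_0(x)=\max_Y\big(M^{\dim Y}-|x^Y|^2\big),\qquad r_0(x)=\max_Y\big(M^{\dim Y}+|x-x^Y|^2\big)^{1/2}.$$
Then $r_0$ is convex, $r_0^2=|x|^2+\beta_0$, and $\beta_0\ge1$. Each term in $\beta_0$ may be replaced by its positive part, which is a function of $x^Y$ with bounded support. So $\beta_0$ is tame.

Suppose that $|n_i\cdot x|<2$ and that $Y$ attains the maximum at $x$. Then $|x^Y|^2\le M^{\dim Y}$. If $n_i\notin Y$, the subspace $Y'=Y+\RR n_i$ gives
$$M^{\dim Y'}-|x^{Y'}|^2\ge(M-5C_0)M^{\dim Y}>\beta_0(x),$$
which is impossible. So on the slab $\{|n_i\cdot x|<2\}$ only subspaces containing $n_i$ matter, and $r_0$ is constant in the direction $n_i$ there.

\emph{Smoothing and scaling.} Let $\zeta$ be a smooth even probability density supported in the unit ball, and let $r_1=(r_0^2*\zeta)^{1/2}$. By Minkowski's inequality $r_1$ is convex. We have $n_i\cdot\nabla r_1=0$ on $\{|n_i\cdot x|<1\}$. Also $r_1^2=|x|^2+\beta_1$, where $\beta_1$ is $\beta_0*\zeta$ plus a positive constant. If $\beta_0$ is $l$-tame, then $\beta_1$ is $(l+1)$-tame, so $\beta_1\in\mathcal T$.

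For $R\ge\ell$ set $r(x)=R\,r_1(x/R)$ and $\psi=r^2/2$. Then $r$ is convex and adapted, $r>|x|$, and $\beta=R^2\beta_1(\cdot/R)\in\mathcal T$. With constants independent of $R$, we have $\Delta^2\psi=O(R^{-2})$ and $\nabla\psi=x+O(R)$. The projection of $\nabla\psi$ on $X^b$ vanishes if $|x^b|<R$, and is $O(|x^b|)$ otherwise. By (\ref{long}), $\nabla\psi\cdot\nabla W=O(R^{-\rho})$. So $|\Er_\psi|\le\eps$ for large $R$.

Finally, $Z=(x+\frac12\nabla\beta)\cdot\nabla$ preserves $\mathcal T$, and $\gamma=x\cdot\nabla\beta+\frac14|\nabla\beta|^2-\beta$ belongs to $\mathcal T$. Hence $\gamma$ and $Z\gamma$ are bounded.\qed

\end{document}
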